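\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\renewcommand{\bar}[1]{\overline{#1}}
\renewcommand{\aa}{{\alpha'}}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathfrak P}
\newcommand{\R}{\mathbb R}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A blow-up criterion via the velocity gradient]{A blow-up criterion for 2d gravity water waves via the velocity gradient alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

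\begin{abstract}
We study two dimensional irrotational gravity water waves of infinite depth, without surface tension. Wu proved that a solution with Sobolev data stays smooth as long as the Kinsey--Wu energy is bounded. We show that it stays smooth as long as the velocity gradient belongs to $L^1_tL^\infty_x$. The data may be large, and no bound is assumed on the slope, the curvature or any H\"older norm of the interface, on the Riemann mapping, or on the Taylor coefficient. Hence a smooth wave can break down at a finite time $T$ only if its interface touches itself or $\int_0^T\|\nabla \mathbf v\|_{L^\infty}\,dt=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let an inviscid, incompressible and irrotational fluid of density one fill an infinitely deep planar region $\Omega(t)$, lying below a free interface $\Sigma(t)$. With gravity $-\mathbf k=(0,-1)$, no air and no surface tension, the velocity $\mathbf v$ and the pressure $P$ obey
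\begin{equation}\label{euler}
\begin{cases}
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\mathbf k-\nabla P,\quad \dv\mathbf v=\curl\mathbf v=0&\text{in }\Omega(t),\\
P=0&\text{on }\Sigma(t),\\
\Sigma(t)\text{ moves with the fluid.}
\end{cases}
\end{equation}
The stability of the motion is governed by the Taylor coefficient $-\partial P/\partial\mathbf n$, where $\mathbf n$ is the outward normal. Wu \cite{wu1} showed that this coefficient has a positive lower bound when the interface is smooth, and proved local wellposedness for arbitrary Sobolev data. The required regularity was lowered in \cite{abz,hit,ait}. At an angled crest the Taylor coefficient vanishes. Kinsey and Wu \cite{kw} found an energy $\mathcal E$ that tolerates this degeneracy. Wu \cite{wu2,wu3} then proved that a smooth solution persists while $\mathcal E$ is bounded, and used this criterion to construct waves with angled crests.

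Which quantities have to become infinite when a smooth wave breaks down? The question was raised by Craig and Wayne \cite{cw}. An interface can touch itself while staying smooth \cite{ccfgg}. Apart from this, one would like a criterion like the one for the Euler equation without a free boundary, where it is enough that $\int\|\nabla\mathbf v\|_{L^\infty}dt$, or even $\int\|\curl\mathbf v\|_{L^\infty}dt$, be finite \cite{bkm}.

To our knowledge, all earlier criteria for \eqref{euler} contain a separate hypothesis on the interface. Those of \cite{cl,wz,wzzz,gi} involve its curvature, and those of \cite{po} involve H\"older norms. Hunter, Ifrim and Tataru \cite{hit} need, in addition to norms of the velocity, upper and lower bounds for the derivative of the Riemann mapping and half a derivative more in $BMO$. The refined estimates of \cite{ait} also use control norms of both the interface and the velocity. Ifrim, Pineau, Tataru and Taylor \cite{iptt} treat bounded domains in any dimension and allow vorticity. Besides $\mathbf v\in L^1_tW^{1,\infty}$, their criterion asks for $\Sigma\in L^1_tC^{1,1/2}\cap L^\infty_tC^{1,\epsilon}$, $\mathbf v\in L^\infty_tC^{1/2+\epsilon}$, and a positive lower bound for the Taylor coefficient. Agrawal \cite{ag} improved Wu's criterion by replacing $\mathcal E$ with a quantity that scales like $\|\nabla\mathbf v\|_{L^\infty}$. That quantity still contains a weighted norm of the second derivative of the interface.

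In this paper we remove every hypothesis on the interface and on the pressure. We prove that a Sobolev solution of the interface equation continues beyond a finite time $T$ whenever
\[
\int_0^T\|\nabla\mathbf v(t)\|_{L^\infty}\,dt<\infty .
\]
The class of data and the notion of solution are those of \cite[Theorem 3.1]{wu2}.

The mechanism can be seen on linear waves. A wave of length $\rho$ has period about $\rho^{1/2}$, and within one period its slope is converted into velocity. So its steepness at time $t$ is bounded by the integral of $\|\nabla\mathbf v\|_{L^\infty}$ over $[t-2\rho^{1/2},t-\rho^{1/2}]$. For $\rho=4^{-k}$ these intervals do not overlap, so the $L^1_t$ norm controls the \emph{sum} of the steepnesses over all scales. In the nonlinear problem the period depends on $|\nabla P|$, which at the outset is bounded neither above nor below. We therefore follow particles inside the fluid, and prove a form of this estimate whose constants do not depend on the size of $\nabla P$. From it we deduce two-sided bounds for the Taylor coefficient and for the derivative of the Riemann mapping. The energy estimate of \cite{hit} and a logarithmic interpolation, as in \cite{bkm}, finish the proof.

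Several of our tools are borrowed. The elliptic equation for the material derivative of the pressure is used in \cite{cl,iptt}. We estimate its solution by a perturbation argument of Meyers type \cite{me}. The function $e_J$ in \S\ref{scale} is a version in time of Tao's frequency envelopes \cite{tao}, and our use of Taylor's formula is related to the pointwise Landau--Kolmogorov inequalities of \cite{ms}.

Section~\ref{prelim} sets up the equations and states the two results on water waves that we quote. Section~\ref{main} contains the main results, which are proved in sections~\ref{proof1} and~\ref{proof2}. Appendix~\ref{ineq} collects some facts from analysis, and Appendix~\ref{iden} derives the identities we use.

\section{Preliminaries}\label{prelim}

\subsection{Notation and convention}
The plane is identified with $\mathbb C$, and $P_-=\{z'=x'+iy':y'<0\}$. The Hilbert transform and the Poisson kernel of $P_-$ are
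\[
\HH f(\aa)=\frac1{\pi i}\,\mathrm{pv.}\!\int\frac{f(\beta')}{\aa-\beta'}\,d\beta',\qquad K_{y'}(x')=\frac{|y'|}{\pi(x'^2+y'^2)}.
\]
We call $K_{y'}*f$ the Poisson extension of $f$. The operator $|D|$ is the Fourier multiplier $|\xi|$, and $|I|$ is the length of an interval $I$. The oscillation of a function on a set is the diameter of its range there. The letters $c,C$ denote positive constants that may change from line to line, and $f\approx g$ means $cg\le f\le Cg$.

\subsection{The interface equation in the Riemann mapping variable}
We use Wu's formulation \cite{wu1,wu2,wu3}. Let $Z(\aa,t)$ be the interface in the Riemann mapping variable, and put $Z_{,\aa}=\partial_\aa Z$ and $D_\aa=Z_{,\aa}^{-1}\partial_\aa$. The velocity and the acceleration on the interface are $Z_t:=(\partial_t+b\partial_\aa)Z$ and $Z_{tt}:=(\partial_t+b\partial_\aa)Z_t$. The equations are
\begin{equation}\label{interface}
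\begin{cases}
\bar Z_{tt}-i=-iA_1/Z_{,\aa},\\
(I-\HH)\bar Z_t=(I-\HH)(Z_{,\aa}-1)=(I-\HH)\big(\frac1{Z_{,\aa}}-1\big)=0,
\end{cases}
\end{equation}
where
\begin{equation}\label{ba}
b=\Re(I-\HH)\frac{Z_t}{Z_{,\aa}},\qquad
A_1=1+\frac1{2\pi}\int\frac{|Z_t(\aa)-Z_t(\beta')|^2}{(\aa-\beta')^2}\,d\beta'\ge1 .
\end{equation}
This system is meaningful whether or not $Z(\cdot,t)$ is one-to-one. When it is, the system is equivalent to \eqref{euler}, and $-\partial P/\partial\mathbf n=A_1/|Z_{,\aa}|$. The Kinsey--Wu energy is
\begin{align*}
\mathcal E={}&\|\bar Z_{t,\aa}\|_{L^2}^2+\|D_\aa^2\bar Z_t\|_{L^2}^2+\Big\|\partial_\aa\frac1{Z_{,\aa}}\Big\|_{L^2}^2+\Big\|D_\aa^2\frac1{Z_{,\aa}}\Big\|_{L^2}^2\\
&+\Big\|\frac1{Z_{,\aa}}D_\aa^2\bar Z_t\Big\|_{\dot H^{1/2}}^2+\|D_\aa\bar Z_t\|_{\dot H^{1/2}}^2+\Big\|\frac1{Z_{,\aa}}\Big\|_{L^\infty}^2,
\end{align*}
where $Z_{t,\aa}=\partial_\aa Z_t$.

\begin{theorem}[Wu]\label{th:wu}
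Let $s\ge4$. Let the data satisfy \eqref{interface}--\eqref{ba} at $t=0$, with $Z_{,\aa}(0)\in L^\infty$, $Z_t(0)\in H^{s+1/2}$ and $Z_{tt}(0)\in H^s$. Then \eqref{interface}--\eqref{ba} has a unique solution on a maximal interval $[0,T^*)$ such that, for all $T<T^*$ and $l=0,1$,
\[
(Z_t,\,Z_{tt},\,Z_{,\aa}-1)\in C^l\big([0,T],H^{s+1/2-l}\times H^{s-l}\times H^{s-l}\big).
\]
If $T^*<\infty$, then $\sup_{[0,T^*)}\mathcal E(t)=\infty$.
\end{theorem}

See \cite[Proposition 2.3, Theorem 3.1 and Remark 3.2]{wu2}; the criterion is published as \cite[Theorem 3.6]{wu3}. By \eqref{interface}, $1/Z_{,\aa}$ is bounded on $\R\times[0,T]$, so $1/Z_{,\aa}-1$ has the same regularity as $Z_{,\aa}-1$.

\subsection{The equation in the lower half plane}\label{halfplane}
As in \cite{wu2,wu3}, we extend the solution to $P_-$. Let $F$ be the Poisson extension of $\bar Z_t$. Let $\Psi$ be the holomorphic function with boundary value $Z$ whose derivative $\Psi_{z'}$ is the Poisson extension of $Z_{,\aa}$. Then $U:=1/\Psi_{z'}$ is the Poisson extension of $1/Z_{,\aa}$, and $U\Psi_t$ is that of $Z_t/Z_{,\aa}-b$. Set
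\begin{equation}\label{VP}
V=U\bar F-U\Psi_t,\qquad \PP=-y'-\tfrac12|F|^2+\tfrac12K_{y'}*|Z_t|^2 .
\end{equation}
Here $\PP$ is the pressure, and $V$ is the velocity of the particles in the variable $z'$. On $\partial P_-$ we have $\PP=0$, and $V=b$ is real. Define
\[
D_t=\partial_t+V\partial_{z'}+\bar V\partial_{\bar{z'}},\qquad \partial_z=U\partial_{z'},\qquad\partial_{\bar z}=\bar U\partial_{\bar{z'}},\qquad \Delta_z=4\partial_z\partial_{\bar z}.
\]
These are the material and the spatial derivatives in the physical coordinate $z=\Psi(z',t)$. We use that coordinate only locally, so $\Psi$ need not be one-to-one. We write $\dot f=D_tf$. The proof is carried out in terms of
\begin{equation}\label{uGq}
u=\partial_zF,\qquad G=-2\partial_z\PP,\qquad q=D_t\PP .
\end{equation}
Thus $|u|$ is the operator norm of $\nabla\mathbf v$, and $|G|=|\nabla P|$. By the maximum principle,
\begin{equation}\label{M}
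M(t):=\|D_\aa\bar Z_t(t)\|_{L^\infty(\R)}=\|u(t)\|_{L^\infty(P_-)} .
\end{equation}

We record the qualitative regularity available for $t<T^*$. Inside $P_-$, the functions $F$, $\Psi$, $U$, $\PP$ and all their spatial derivatives are $C^1$ in time. Each of $V$, $u$, $G$, $q$ is a polynomial in Poisson extensions of $H^2(\R)$ functions. So each is bounded and Lipschitz on $\bar P_-$, locally uniformly in $t$, and has its gradient in $L^2(P_-)$. Also $u\in L^2(P_-)$. Since $D_t$ is tangent to the boundary, $q=0$ on $\partial P_-$.

\subsection{An energy estimate}
The pair $(\mathbf W,R)=(Z_{,\aa}-1,\bar Z_t)$ solves system (1.3) of \cite{hit}, whose coefficient $1+a$ is $A_1$. The control norms of that paper are
\begin{align*}
\mathsf A&=\|Z_{,\aa}-1\|_{L^\infty}+\|1-1/Z_{,\aa}\|_{L^\infty}+\||D|^{1/2}\bar Z_t\|_{L^\infty\cap B^{0,\infty}_2},\\
\mathsf B&=\||D|^{1/2}(Z_{,\aa}-1)\|_{BMO}+\|\bar Z_{t,\aa}\|_{BMO}.
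\end{align*}
The $B^{0,\infty}_2$ norm is the $\ell^2$ sum of the $L^\infty$ norms of the Littlewood--Paley pieces.

\begin{theorem}[Hunter, Ifrim and Tataru {\cite[Proposition 3.1]{hit}}]\label{th:hit}
For each integer $j\ge0$ there is a functional $E_j$, comparable to $\|\partial_\aa^j\mathbf W\|_{L^2}^2+\|\partial_\aa^jR\|_{\dot H^{1/2}}^2$, such that $\frac d{dt}E_j\le C\,\mathsf B\,E_j$ along solutions. All constants depend only on $j$ and on an upper bound for $\mathsf A$, which need not be small.
\end{theorem}

We use this for $j\le2$. Let
\[
\mathcal N(t)=2+\sum_{j=0}^2\Big(\|\partial_\aa^j(Z_{,\aa}-1)\|_{L^2}^2+\|\partial_\aa^j\bar Z_t\|_{\dot H^{1/2}}^2\Big).
\]
For $t_0<t_1<T^*$, Gronwall's inequality gives
\begin{equation}\label{gronwall}
\mathcal N(t_1)\le C\mathcal N(t_0)\exp\Big(C\int_{t_0}^{t_1}\mathsf B\,dt\Big),
\end{equation}
where $C$ depends only on an upper bound for $\mathsf A$ on $[t_0,t_1]$.

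\section{The main results}\label{main}

\begin{theorem}[A blow-up criterion via the velocity gradient]\label{th:main}
Let $s\ge4$, and let $Z$ be the solution of Theorem~\ref{th:wu}, with maximal time of existence $T^*$. If $T^*<\infty$, then
\begin{equation}\label{criterion}
\int_0^{T^*}\|D_\aa\bar Z_t(t)\|_{L^\infty}\,dt=\infty .
\end{equation}
\end{theorem}

\begin{remark}
1. Since $\partial_\aa(D_\aa\bar Z_t)^2=2\bar Z_{t,\aa}D_\aa^2\bar Z_t$, we have $M(t)^2\le\mathcal E(t)$. So Theorem~\ref{th:main} contains the criterion of Theorem~\ref{th:wu}.

2. The quantity $|D_\aa\bar Z_t|$ is the size of the arclength derivative of the velocity along the interface. The integral in \eqref{criterion} is therefore independent of the parametrization. It is also invariant under the scaling $Z\mapsto\lambda^{-1}Z(\lambda\aa,\lambda^{1/2}t)$.

3. Like \cite[Theorem 3.1]{wu2}, the theorem concerns Sobolev data. We make no claim about continuing the solutions of \cite{wu2,wu3,ag} that have angled crests from the start, nor about whether \eqref{criterion} actually occurs.
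\end{remark}

\begin{corollary}\label{cor:main}
Suppose also that $Z(\cdot,0)$ is one-to-one. Let $T_*\le T^*$ be the largest time such that $Z(\cdot,t)$ is one-to-one for $0\le t<T_*$, so that $Z$ gives a solution of \eqref{euler} on $[0,T_*)$. Then $T_*>0$. If $T_*<\infty$, exactly one of the following holds:
\begin{enumerate}
\item $\int_0^{T_*}\|\nabla\mathbf v(t)\|_{L^\infty(\Omega(t))}\,dt=\infty$;
\item the solution keeps the regularity of Theorem~\ref{th:wu} on $[0,T_*]$, and the interface intersects itself at time $T_*$.
\end{enumerate}
\end{corollary}

\section{The proof of Theorem~\ref{th:main}}\label{proof1}

We argue by contradiction. Throughout this section we assume
\begin{equation}\label{assume}
T^*<\infty,\qquad\int_0^{T^*}M(t)\,dt<\infty .
\end{equation}
Constants may depend on the solution. They do not depend on the time $t<T^*$, on the point under consideration, or on any free parameter in a statement unless this is indicated. The theorem will follow from two propositions.

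\begin{proposition}\label{step1}
On $\R\times[0,T^*)$ we have $A_1/|Z_{,\aa}|\approx1$ and $|Z_{,\aa}|\approx 1$. Moreover $\sup_{[0,T^*)}\mathsf A(t)<\infty$.
\end{proposition}

\begin{proposition}\label{step2}
There is $\lambda_0>0$ such that for $0<\lambda\le\lambda_0$ and $0<r\le\lambda^2$,
\[
\int_{T^*-\lambda}^{T^*}r^{1/2}\|\Psi_{z'z'}(\cdot-ir,t)\|_{L^\infty(\R)}\,dt\le C\int_{T^*-2\lambda}^{T^*}(1+M(t))\,dt .
\]
\end{proposition}

After the preparations in \S\ref{lagr}, the central estimate is proved in \S\ref{scale}. The two propositions are proved in \S\ref{proof-prop1} and \S\ref{proof-prop2}, and the theorem in \S\ref{complete}.

\subsection{Lagrangian coordinates and two elliptic estimates}\label{lagr}
Let $\epsilon_0$ be the universal constant chosen in the proof of Lemma~\ref{weighted} below. Fix $T_0<T^*$ with $\int_{T_0}^{T^*}M\le\epsilon_0$. For $\zeta\in\bar P_-$ and $T_0\le t<T^*$ define
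\[
h_t=V(h,t),\qquad h(\zeta,T_0)=\zeta,\qquad X(\zeta,t)=\Psi(h(\zeta,t),t).
\]
Each $h(\cdot,t)$ is a bi-Lipschitz homeomorphism of $\bar P_-$, smooth in $P_-$. For now its Lipschitz constants are bounded only on compact subintervals of $[T_0,T^*)$.

We regard $F,\PP,u,G,q$ also as functions of $(\zeta,t)$, by composing with $h$. A dot is then the time derivative at fixed $\zeta$. The symbols $\nabla$, $\dv$ and $\Delta$ without subscript refer to $\zeta$. We write
\[
\zeta=\alpha-i\rho,\qquad B_\zeta=\{\zeta':|\zeta'-\zeta|<\rho/2\},\qquad Y(\zeta,t)=|\Im h(\zeta,t)| .
\]
So $\rho=\rho(\zeta)$ is the depth of the label, and $Y$ is the value of $|y'|$ at the particle.

Since $\dot X=\bar F$, we have $|\partial_t(\nabla X\,\xi)|=|u|\,|\nabla X\,\xi|$ for every vector $\xi$. Hence for $\xi\neq0$ and $T_0\le t'\le t<T^*$,
\begin{equation}\label{distortion}
e^{-\int_{t'}^tM}\le\frac{|\nabla X(\zeta,t)\xi|}{|\nabla X(\zeta,t')\xi|}\le e^{\int_{t'}^tM}.
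\end{equation}
The map $X(\cdot,T_0)=\Psi(\cdot,T_0)$ is conformal, with derivative bounded above and below. So the ratio of the singular values of $\nabla X$ is at most $e^{2\epsilon_0}$, and there is a constant $L$ such that
\begin{equation}\label{bilip}
L^{-1}|\xi|\le|\nabla X\,\xi|\le L|\xi|\qquad\text{on }P_-\times[T_0,T^*).
\end{equation}

\begin{lemma}\label{interior}
Let $\zeta\in P_-$ and $t\in[T_0,T^*)$. Put $a=\sup_{B_\zeta}|G|$ and $\mu=\sup_{B_\zeta}|u|$ at time $t$. Then at $(\zeta,t)$,
\begin{gather}
\rho|u|^2+\rho|\dot u|\le Ca,\label{int1}\\
|\dot G|+\rho|\ddot u|\le C\mu a+C\inf_{k\in\R}\rho^{-3}\int_{B_\zeta}|q-k|,\label{int2}\\
\rho|G|\le C\PP.\label{int3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the disc of radius $r=\rho/(2L)$ about $X(\zeta,t)$. By \eqref{bilip}, its radii lift under $X(\cdot,t)$ to curves that start at $\zeta$ and stay in $B_\zeta$. This defines a smooth inverse branch $\mathcal D\to B_\zeta$, and we work on $\mathcal D$ in the coordinate $z$.

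The function $u$ is holomorphic, and $G_{\bar z}=|u|^2$ by \eqref{id1}. For a disc $\mathcal D'\Subset\mathcal D$ with center $z_1$ and radius $r_1$,
\[
\pi r_1^2|u(z_1)|^2\le\int_{\mathcal D'}|u|^2=\frac1{2i}\oint_{\partial\mathcal D'}G\,dz\le\pi r_1a .
\]
So $|u|^2\le4a/r$ on $\frac34\mathcal D$. Cauchy's estimates for $u$, and interior estimates for the equation $G_{\bar z}=|u|^2$, give
\[
|\nabla_z^ju|\le C\mu r^{-j},\qquad|\nabla_z^jG|\le Car^{-j}\qquad\text{on }\tfrac12\mathcal D,\quad j\le2 .
\]
As $\dot u=G_z$, this proves \eqref{int1}.

By \eqref{id3}, $\Delta_zq=-8\Re(\bar uG_z)$. On $\frac12\mathcal D$ this function is bounded by $C\mu a/r$, and its gradient by $C\mu a/r^2$. Interior estimates for the Poisson equation give, at the center,
\[
|\nabla_zq|+r|\nabla^2_zq|\le C\mu a+Cr^{-3}\int_{\mathcal D}|q-k| .
\]
Now \eqref{int2} follows from \eqref{id2}.

Finally, $|y'|$ is a positive harmonic function on $\mathcal D$, and its gradient has length $|U|$. So $|U|\le2|y'|/r$ at the center. By \eqref{p1}, $|G|\le|U|\PP/|y'|$. This gives \eqref{int3}.
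\end{proof}

For $\zeta=\alpha-i\rho\in P_-$ we introduce the weighted average
\[
\|f\|_\zeta=\Big(\rho^{-2}\int_{P_-}|f(\zeta')|^{3/2}\Big(1+\frac{|\zeta'-\alpha|}\rho\Big)^{-7/4}d\zeta'\Big)^{2/3},
\]
where $d\zeta'$ is area measure.

\begin{lemma}\label{weighted}
For $\zeta\in P_-$ and $t\in[T_0,T^*)$ we have $\|\nabla q\|_\zeta\le C\|uG\|_\zeta$.
\end{lemma}

\begin{proof}
By \eqref{id3}, $\Delta_zq=-8\Re\partial_z(\bar uG)$. In the variable $\zeta$ this reads
\[
\dv(\mathcal G\nabla q)=\dv\mathbf g,\qquad\mathcal G=(\det\nabla X)(\nabla X)^{-1}(\nabla X)^{-T},\qquad|\mathbf g|\le C|uG| .
\]
The matrix $\mathcal G$ is symmetric, with eigenvalues in $[e^{-2\epsilon_0},e^{2\epsilon_0}]$. Put $\mathbf f=\mathbf g+(I-\mathcal G)\nabla q$, so that $\Delta q=\dv\mathbf f$. By \S\ref{halfplane}, $\nabla q$ and $\mathbf f$ belong to $L^2(P_-)$, and $q$ vanishes on the boundary.

Extend $q$ and the first component of $\mathbf f$ as odd functions across $\R$, and the second component as an even function. The equation then holds in the whole plane, and $\nabla q=\nabla\Delta^{-1}\dv\mathbf f$. Proposition~\ref{riesz}, after a translation and a dilation, gives
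\[
\|\nabla q\|_\zeta\le C_*\|\mathbf g\|_\zeta+C_*(e^{2\epsilon_0}-1)\|\nabla q\|_\zeta ,
\]
with $C_*$ universal. The left side is finite by H\"older's inequality, since $\nabla q\in L^2$. We define $\epsilon_0$ by $C_*(e^{2\epsilon_0}-1)=\frac12$ and absorb the last term.
\end{proof}

\subsection{An estimate at each scale}\label{scale}
Let $J\subset[T_0,T^*)$ be a compact interval. For $t\in J$ and $\tau>0$ set
\begin{equation}\label{envelope}
e_J(t,\tau)=\Big(\frac\tau{|J|}\Big)^{1/5}+\Big(\int_JM(t')^{5/6}k_\tau(t-t')^{1/6}\,dt'\Big)^{6/5},\qquad k_\tau(x)=\frac\tau{(\tau+|x|)^2}.
\end{equation}
It matters that $M$ enters with a power smaller than one. This is what makes $e_J$ integrable against $d\tau/\tau$ when $M$ is only in $L^1$.

\begin{lemma}\label{env}
The following hold with universal constants, for $t,t'\in J$.
\begin{enumerate}
\item[(a)] $e_J(t,\tau')\le\max(\tau/\tau',\tau'/\tau)^{1/5}e_J(t,\tau)$. If $|t'-t|\le\tau$, then $e_J(t',\tau)\le2e_J(t,\tau)$.
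\item[(b)] If $I$ is an interval with $t\in I\subset J$ and $|I|=\theta\tau$, $0<\theta\le1$, then
\[
\tau\Big(\frac1{|I|}\int_IM^{5/6}\Big)^{6/5}\le2\theta^{-6/5}e_J(t,\tau).
\]
\item[(c)] For every $\sigma>0$,
\[
e_J(t,\sigma)+\int_0^\sigma e_J(t,\tau)\frac{d\tau}\tau\le C\Big(\frac\sigma{|J|}\Big)^{1/5}+C\int_JM .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $|\tau\partial_\tau\log k_\tau|\le1$, and $k_\tau(x')\le4k_\tau(x)$ for $|x-x'|\le\tau$. Part (b) holds because $k_\tau(t-\cdot)\ge1/(4\tau)$ on $I$.

For (c), let $\psi_\tau(x)=\min(|x|/\tau,\tau/|x|)^{1/10}$. The integral $\int_\R k_\tau\psi_\tau^{-5}\,dx$ is finite and independent of $\tau$. Write $M^{5/6}k_\tau^{1/6}=(M\psi_\tau)^{5/6}(k_\tau\psi_\tau^{-5})^{1/6}$. By H\"older's inequality, the second term of \eqref{envelope} is at most $C\int_JM(t')\psi_\tau(t-t')\,dt'$. It remains to note that $\psi_\tau\le1$, and that $\int_0^\infty\psi_\tau(x)\,d\tau/\tau=20$ for $x\ne0$.
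\end{proof}

In the next proposition, $\tau(\zeta)$ should be thought of as the period of a wave of length $\rho$ under gravity $w(\zeta)$.

\begin{proposition}\label{key}
Let $J\subset[T_0,T^*)$ be a compact interval. Let $w$ be a positive function on $P_-$ such that, for all $\zeta,\zeta'\in P_-$ and $t\in J$,
\begin{equation}\label{w}
|G(\zeta,t)|\le w(\zeta),\qquad w(\zeta')\le w(\zeta)\Big(1+\frac{|\zeta'-\zeta|}{\rho(\zeta)}\Big)^{1/10}.
\end{equation}
Put $\tau=\tau(\zeta)=(\rho(\zeta)/w(\zeta))^{1/2}$. Then on $P_-\times J$,
\begin{equation}\label{keyest}
\tau|u|+\tau^2|\dot u|+\tau^2|\nabla G|+\frac\tau w|\dot G|\le C\,e_J(t,\tau),
\end{equation}
where $C$ depends only on $L$.
\end{proposition}

\begin{proof}
Write $e=e_J$, and let
\[
S=\sup_{P_-\times J}\frac{\tau(\zeta)|u(\zeta,t)|}{e(t,\tau(\zeta))}.
\]

\emph{Step 1. $S$ is finite.} By \eqref{int1} and \eqref{w},
\begin{equation}\label{trivial}
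\tau|u|+\tau^2|\dot u|\le C\qquad\text{on }P_-\times J .
\end{equation}
Where $\tau\ge|J|$ we have $e\ge1$, so there $\tau|u|+\tau^2|\dot u|\le Ce$. Where $\tau\le|J|$ we have $\tau|u|/e\le|J|\max_JM$. Hence $S<\infty$.

\emph{Step 2. Controlling $\dot G$ and $\ddot u$ by $S$.} Fix $\zeta=\alpha-i\rho$ and $t\in J$. Let $w$, $\tau$ and $e=e(t,\tau)$ denote the values at this point. For $\zeta'\in P_-$ put
\[
R=1+|\zeta'-\alpha|/\rho,\qquad\eta=\rho(\zeta')/\rho,\qquad\tau'=\tau(\zeta').
\]
By \eqref{w}, $w(\zeta')\le(2R)^{1/10}w$, and so $\tau/\tau'\le(2R)^{1/20}\eta^{-1/2}$. By Lemma~\ref{env}(a),
\[
|u(\zeta',t)|\le\frac{Se(t,\tau')}{\tau'}\le\frac{Se}\tau\max\Big\{\Big(\frac\tau{\tau'}\Big)^{6/5},\Big(\frac\tau{\tau'}\Big)^{4/5}\Big\}.
\]
We obtain
\begin{equation}\label{tails}
|u(\zeta',t)|\le\frac{CSe}\tau R^{3/50}(\eta^{-3/5}+\eta^{-2/5}),\qquad|G(\zeta',t)|\le CwR^{1/10}.
\end{equation}
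Since $\frac32(\frac3{50}+\frac1{10})-\frac74<-\frac32$, it follows that
\[
\|uG\|_\zeta^{3/2}\le C\Big(\frac{Swe}\tau\Big)^{3/2}\int_0^\infty\!\!\int_\R\frac{\eta^{-9/10}+\eta^{-3/5}}{(1+|x|+\eta)^{3/2}}\,dx\,d\eta .
\]
The double integral equals $4\int_0^\infty(1+\eta)^{-1/2}(\eta^{-9/10}+\eta^{-3/5})\,d\eta$, which is finite. Poincar\'e's inequality and Lemma~\ref{weighted} now give
\[
\inf_k\rho^{-3}\int_{B_\zeta}|q-k|\le C\rho^{-2}\int_{B_\zeta}|\nabla q|\le C\|\nabla q\|_\zeta\le CSwe/\tau .
\]
By \eqref{tails}, the product $\sup_{B_\zeta}|u|\,\sup_{B_\zeta}|G|$ obeys the same bound. From \eqref{int2} and $\rho=w\tau^2$ we conclude that
\begin{equation}\label{second}
\frac\tau w|\dot G|+\tau^3|\ddot u|\le CS\,e(t,\tau)\qquad\text{on }P_-\times J .
\end{equation}

\emph{Step 3. Controlling $S$.} Let $\tau=\tau(\zeta)\le|J|$, $t\in J$ and $0<\theta\le1$. Choose an interval $I$ of length $\theta\tau$ with $t\in I\subset J$. Consider the affine function $\ell(t')=u(\zeta,t)+(t'-t)\dot u(\zeta,t)$. Taylor's formula, \eqref{second} and Lemma~\ref{env}(a) give
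\[
|\ell(t')|\le M(t')+C\theta^2Se(t,\tau)/\tau,\qquad t'\in I .
\]
By scaling and compactness, every complex affine function satisfies
\[
\sup_I|\ell|+|I||\ell'|\le C\Big(\frac1{|I|}\int_I|\ell|^{5/6}\Big)^{6/5}.
\]
Together with Lemma~\ref{env}(b), this yields
\begin{equation}\label{absorb}
\tau|u|+\theta\tau^2|\dot u|\le C(\theta^{-6/5}+\theta^2S)\,e(t,\tau)\qquad\text{at }(\zeta,t).
\end{equation}
The points with $\tau\ge|J|$ were treated in Step 1. Hence $S\le C\theta^{-6/5}+C\theta^2S$, with $C$ depending only on $L$. We fix $\theta$ so that $C\theta^2\le\frac12$. Since $S$ is finite, we get $S\le C$.

The bounds for $\dot u$ and $\dot G$ in \eqref{keyest} now follow from \eqref{absorb}, Step 1 and \eqref{second}. Finally, $|\nabla G|\le C(|\dot u|+|u|^2)$ by \eqref{id1}, and $\tau^2|u|^2\le C\tau|u|$ by \eqref{trivial}.
\end{proof}

\begin{corollary}\label{osc}
There is a constant $C_0$, depending only on $L$, with the following property. Let $J=[t_0-\sigma,t_0]\subset[T_0,T^*)$, $\alpha_0\in\R$ and $a>0$. Suppose that
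\begin{equation}\label{H}
|G(\zeta,t)|\le a\Big(1+\frac{|\zeta-\alpha_0|}{a\sigma^2}\Big)^{1/10}\qquad\text{on }\bar P_-\times J .
\end{equation}
Then for $0<\delta\le1$, the oscillation of $G$ on
\[
\{\zeta\in\bar P_-:|\zeta-\alpha_0|\le a\delta^2\sigma^2\}\times[t_0-\delta\sigma,t_0]
\]
is at most $C_0\,a\,\big(\delta^{1/5}+\int_JM\big)$.
\end{corollary}

\begin{proof}
Let $w$ be the right side of \eqref{H}. It satisfies \eqref{w}, because $|\zeta-\alpha_0|\ge\rho$. Put $r=a\delta^2\sigma^2$. On the rectangle $|\alpha-\alpha_0|\le r$, $0<\rho\le r$ we have $a\le w\le2a$. So there, by \eqref{keyest} and Lemma~\ref{env}(a),
\[
|\nabla G|\le\frac{Ca}\rho\,e_J\big(t,\sqrt{\rho/a}\big),\qquad|\dot G|\le\frac{Ca}{\sqrt{\rho/a}}\,e_J\big(t,\sqrt{\rho/a}\big).
\]
Join a point $(\zeta,t)$ of the given set to $(\alpha_0-ir,t_0)$ by moving vertically to depth $r$, then horizontally, then in time. Along the first segment $G$ changes by at most $Ca\int_0^{\delta\sigma}e_J(t,\tau)\,d\tau/\tau$. Along each of the other two it changes by at most $Ca\sup_{t'\in J}e_J(t',\delta\sigma)$. Now apply Lemma~\ref{env}(c).
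\end{proof}

\subsection{The proof of Proposition~\ref{step1}}\label{proof-prop1}
Let $m(\sigma)$ be the supremum of $\int_JM$ over the intervals $J\subset[T_0,T^*)$ of length at most $\sigma$. By \eqref{assume}, $m(\sigma)\to0$ as $\sigma\to0$. Fix $\delta_0\in(0,1]$ and $\sigma_0\in(0,T^*-T_0)$ such that
\begin{equation}\label{quarter}
C_0\big(\delta_0^{1/5}+m(\sigma_0)\big)\le\tfrac14 ,
\end{equation}
and put $T_1=T_0+\sigma_0$. On $[0,T_1]$ the assertions follow from the regularity in Theorem~\ref{th:wu}. So only the times $t\ge T_1$ are at issue.

\subsubsection*{Step 1. An upper bound for the pressure gradient}
For $T_0\le t<T^*$ let
\[
\hat a(t)=\sup_{\bar P_-\times[T_0,t]}|G|,\qquad\Lambda(t)=\|F(T_0)\|_{L^\infty}+\int_{T_0}^t(1+\hat a).
\]
Since $\dot F=i+G$, we have $\|F(t)\|_{L^\infty}\le\Lambda(t)$. By \eqref{id0}, $|U|=|G|/A_1\le|G|$ on the boundary, so $\|U(t)\|_{L^\infty}\le\hat a(t)$.

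The function $\Im(U\Psi_t)$ is the Poisson extension of the boundary value of $\Im(U\bar F)$. Hence $|\Im V|\le2\Lambda\hat a\le(\Lambda^2)'$, and
\begin{equation}\label{Yrho}
|Y(\zeta,t)-\rho|\le\Lambda(t)^2 .
\end{equation}
By \eqref{int3} and \eqref{p1}, it follows that
\begin{equation}\label{deep}
|G(\zeta,t)|\le C\big(1+\Lambda(t)^2/\rho\big).
\end{equation}

Fix $t_1\in[T_1,T^*)$, and put $a=\hat a(t_1)>0$ and $r=a\delta_0^2\sigma_0^2$. Then \eqref{H} holds with $\sigma=\sigma_0$, for every $\alpha_0$ and every $t_0\in[T_1,t_1]$. Corollary~\ref{osc} and \eqref{quarter} give
\[
|G(\alpha_0-i\rho,t_0)-G(\alpha_0-ir,t_0)|\le a/4,\qquad 0\le\rho\le r .
\]
We use \eqref{deep} at the depths $\rho\ge r$, and obtain
\[
a\le\hat a(T_1)+\frac a4+C+\frac{C\Lambda(t_1)^2}a .
\]
Therefore $\hat a(t_1)\le C(1+\Lambda(t_1))$. This says that $\Lambda'\le C(1+\Lambda)$ on $[T_1,T^*)$. By Gronwall's inequality,
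\begin{equation}\label{upper}
\Lambda_*:=\sup_{[T_0,T^*)}\Lambda<\infty,\qquad a_*:=\sup_{\bar P_-\times[T_0,T^*)}|G|<\infty .
\end{equation}

\subsubsection*{Step 2. A weak lower bound for the pressure}
We claim that for each $\nu>0$ there is $c_\nu>0$ such that
\begin{equation}\label{hopf}
\PP(\zeta,t)\ge Y(\zeta,t)\ge c_\nu\rho^{1+\nu},\qquad0<\rho\le1,\quad T_0\le t<T^* .
\end{equation}
The first inequality is part of \eqref{p1}. For the second, choose $T_\nu\in[T_0,T^*)$ with $\exp(2\int_{T_\nu}^{T^*}M)\le1+\nu$. For $t\le T_\nu$ the maps $h(\cdot,t)$ are uniformly bi-Lipschitz, and the claim is clear.

Let $t>T_\nu$. Since $\Psi$ is locally conformal, \eqref{distortion} shows that $h(\cdot,t)\circ h(\cdot,T_\nu)^{-1}$ is a $(1+\nu)$-quasiconformal map of $P_-$ onto itself. Let $\zeta_1=\alpha-i(\Lambda_*^2+1)$. Then $Y(\zeta_1,t)\ge1$ by \eqref{Yrho}. As $h(\cdot,T_\nu)$ is bi-Lipschitz, the hyperbolic distance between $h(\zeta,T_\nu)$ and $h(\zeta_1,T_\nu)$ is at most $\log(1/\rho)+C_\nu$. By Proposition~\ref{mori},
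\[
\log\frac{Y(\zeta_1,t)}{Y(\zeta,t)}\le d_{\rm hyp}\big(h(\zeta,t),h(\zeta_1,t)\big)\le(1+\nu)\log\frac1\rho+C_\nu .
\]
This proves \eqref{hopf}.

\subsubsection*{Step 3. A lower bound for the Taylor coefficient}
We show that if $G$ were very small at a boundary point, it would decay towards that point at a fixed power rate, which \eqref{hopf} forbids. Put
\[
\kappa=\delta_0/32,\qquad a_k=2^{-k}a_*,\qquad\sigma_k=\kappa^k\sigma_0,\qquad r_k=a_k\sigma_k^2=(\kappa^2/2)^kr_0 .
\]
Fix $\alpha_0\in\R$ and $t_0\in[T_1,T^*)$. Let $(H_k)$ be the statement \eqref{H} with $a=a_k$ and $\sigma=\sigma_k$. By \eqref{upper}, $(H_0)$ is true. We claim that
\begin{equation}\label{induct}
(H_k)\ \text{ and }\ |G(\alpha_0,t_0)|\le a_k/4\quad\Longrightarrow\quad(H_{k+1}).
\end{equation}
Indeed, let $t\in[t_0-\sigma_{k+1},t_0]$. If $|\zeta-\alpha_0|\le\delta_0^2r_k$, then Corollary~\ref{osc} and \eqref{quarter} give $|G(\zeta,t)|\le a_k/2=a_{k+1}$. If $|\zeta-\alpha_0|\ge\delta_0^2r_k$, then
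\[
1+\frac{|\zeta-\alpha_0|}{r_k}\le\frac{2|\zeta-\alpha_0|}{\delta_0^2r_k}=2^{-10}\,\frac{|\zeta-\alpha_0|}{r_{k+1}},
\]
and the required bound follows from $(H_k)$. This proves \eqref{induct}.

Next, suppose that $(H_k)$ holds and $r_k\le1$. Since $|\nabla\PP|\le L|G|$ and $\PP$ vanishes on the boundary, $\PP(\alpha_0-ir_k,t_0)\le2La_kr_k$. Choose $\nu>0$ with $(\kappa^2/2)^\nu=3/4$. Then \eqref{hopf} gives
\[
c_\nu r_0^\nu(3/4)^k\le2La_*2^{-k}.
\]
So there is an integer $k_*$, independent of $(\alpha_0,t_0)$, for which $(H_{k_*})$ is false. By \eqref{induct}, $|G(\alpha_0,t_0)|>a_k/4$ for some $k<k_*$. Thus $|G|\ge a_{k_*}/4$ on $\partial P_-\times[T_1,T^*)$. With \eqref{id0} and \eqref{upper}, this shows that $A_1/|Z_{,\aa}|\approx1$.

Apply Corollary~\ref{osc} once more, with $a=a_*$. Take $\delta$ and $\sigma\le\sigma_0$ so small that $C_0a_*(\delta^{1/5}+m(\sigma))\le a_{k_*}/8$. We find $\rho_0\in(0,1]$ such that
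\begin{equation}\label{lower}
|G(\zeta,t)|\ge c,\qquad0\le\rho\le\rho_0,\quad T_1\le t<T^* .
\end{equation}

\subsubsection*{Step 4. Controlling $Z_{,\aa}$}
For $t\in[T_1,T^*)$ define
\[
\omega_t(r)=e_{[t-\sigma_0,t]}\big(t,\sqrt{r/a_*}\big).
\]
By Lemma~\ref{env}, $\omega_t$ is continuous on $(0,\infty)$, and uniformly in $t$,
\begin{equation}\label{dini}
\omega_t(r')\le\max(r/r',r'/r)^{1/10}\omega_t(r),\qquad\int_0^R\omega_t(r)\frac{dr}r\le C(1+R^{1/10}).
\end{equation}
Proposition~\ref{key} with $w=a_*$, together with \eqref{trivial}, gives
\begin{equation}\label{uomega}
\rho^{1/2}|u|+\rho|\dot u|\le C\min\{1,\omega_t(\rho)\}\qquad\text{on }P_-\times[T_1,T^*).
\end{equation}

On the strip $\mathcal S=\{0<\rho<\rho_0\}$ we have $\PP\approx\rho$, by \eqref{upper}, \eqref{int3} and \eqref{lower}. So \eqref{lower}, \eqref{dini} and \eqref{uomega} provide a constant $C_1$ with
\[
2|u|^2\le C_1\frac{\omega_t(\PP)}\PP|G|^2\qquad\text{on }\mathcal S .
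\]
For fixed $t$, define $\varphi$ by $\varphi(0)=0$ and $\varphi'(p)=\exp\big(C_1\int_0^p\omega_t(r)\,dr/r\big)$. By \eqref{id1},
\[
\Delta_z\varphi(\PP)=\varphi''(\PP)|G|^2-2\varphi'(\PP)|u|^2\ge0\qquad\text{on }\mathcal S .
\]
Also $\PP\le\varphi(\PP)\le C$ on $\mathcal S$ by \eqref{dini}, and $Y\ge c$ on $\{\rho=\rho_0\}$ by \eqref{hopf}.

Hence there is $C_2$, independent of $t$, such that $\varphi(\PP)-C_2|y'|$ is nonpositive on the boundary of $h(\mathcal S,t)$. This function of $z'$ is subharmonic and bounded above in $h(\mathcal S,t)\subset P_-$. By the Phragm\'en--Lindel\"of principle, $\PP\le C_2|y'|$ there. Letting $y'\to0$ and using \eqref{id0}, we get $A_1\le C_2$. Thus $A_1\approx1$, and Step 3 gives $|Z_{,\aa}|\approx1$.

The maximum principle, applied to $\Psi_{z'}$ and to $U$, extends this bound to $P_-$. By \eqref{bilip}, the maps $h(\cdot,t)$ are then uniformly bi-Lipschitz. We record that
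\begin{equation}\label{conf}
|\Psi_{z'}|\approx1,\qquad Y\approx\rho\qquad\text{on }P_-\times[T_1,T^*).
\end{equation}

\subsubsection*{Step 5. Controlling $\mathsf A$}
We have $F_{z'}=\Psi_{z'}u$ and $|F|\le\Lambda_*$. By \eqref{uomega}, \eqref{conf} and Cauchy's estimate,
\begin{equation}\label{Fprime}
|F_{z'}(x'-ir,t)|\le C\min\big\{r^{-1/2}\omega_t(r),\ r^{-1/2},\ r^{-1}\big\}.
\end{equation}
By \eqref{dini}, $\int_0^\infty\|F_{z'}(\cdot-ir,t)\|_{L^\infty}r^{-1/2}\,dr\le C$. Proposition~\ref{besov} now bounds the last term of $\mathsf A$, and \eqref{conf} bounds the first two. This proves Proposition~\ref{step1}.\qed

\subsection{The proof of Proposition~\ref{step2}}\label{proof-prop2}
In this subsection all times lie in $[T_1,T^*)$.

\subsubsection*{Step 1. Controlling $q$ and $\ddot u$}
By \eqref{M}, \eqref{conf} and \eqref{Fprime}, $|u|\le C(1+M(t))/(1+|y'|)$. So \eqref{id3}, \eqref{uomega} and \eqref{conf} give
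\[
|\Delta_{z'}q|\le g(|y'|),\qquad g(r):=C(1+M(t))\frac{\min\{1,\omega_t(r)\}}{r(1+r)} .
\]
By \eqref{dini}, $\int_0^\infty g\le C(1+M(t))$. The function $\chi(r)=\int_0^\infty\min(r,r')g(r')\,dr'$ satisfies $\chi''=-g$ and $0\le\chi(r)\le r\int_0^\infty g$. Hence the functions $\pm q-\chi(|y'|)$ are subharmonic and bounded above in $P_-$, and they vanish on the boundary. It follows that $|q|\le C(1+M(t))|y'|$. By \eqref{int2}, \eqref{upper} and \eqref{conf},
\begin{equation}\label{uddot}
\rho|\ddot u(\zeta,t)|\le C(1+M(t)).
\end{equation}

\subsubsection*{Step 2. Controlling $\Psi_{z'z'}$}
Choose $\lambda_0\le\min\{1,(T^*-T_1)/2\}$ so small that $Y\le\lambda_0^2$ implies $\rho\le\rho_0$. This is possible by \eqref{conf}. Let $0<r\le\lambda^2\le\lambda_0^2$ and $T^*-\lambda\le t<T^*$. Given $z'=x'-ir$, let $\zeta$ be the label with $h(\zeta,t)=z'$, so that $\rho\approx r$. Taylor's formula on $[t-\sqrt r,t]$ and \eqref{uddot} give
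\begin{equation}\label{udot}
\sqrt r\,|\dot u(\zeta,t)|\le M(t)+M(t-\sqrt r)+\frac C{\sqrt r}\int_{t-\sqrt r}^t(1+M).
\end{equation}

Next, $|F_{z'}|\le CM(t)$, and $|F_{z'}|\le C|y'|^{-1/2}$ by \eqref{Fprime}. So on $\bar P_-$ the function $F$ is Lipschitz with constant $CM(t)$, and $\frac12$-H\"older with constant $C$. By \eqref{p2},
\begin{equation}\label{Pzz}
|\PP_{z'z'}(z',t)|\le CM(t)\int|\beta'-z'|^{-3/2}\,d\beta'\le CM(t)r^{-1/2}.
\end{equation}

By \eqref{id4}, $\Psi_{z'z'}=-\Psi_{z'}^2U_{z'}=-(\Psi_{z'}^2\dot u+2\PP_{z'z'})/G$. Combining \eqref{lower}, \eqref{conf}, \eqref{udot} and \eqref{Pzz}, we find
\[
\sqrt r\,\|\Psi_{z'z'}(\cdot-ir,t)\|_{L^\infty}\le C\Big(M(t)+M(t-\sqrt r)+\frac1{\sqrt r}\int_{t-\sqrt r}^t(1+M)\Big).
\]
Integrating in $t$ and using $\sqrt r\le\lambda$ proves Proposition~\ref{step2}.\qed

\subsection{Completing the proof of Theorem~\ref{th:main}}\label{complete}
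Let $0<\lambda\le\lambda_0$ and $T_2=T^*-\lambda$. Fix $t_1\in(T_2,T^*)$, and put $N=\max_{[T_2,t_1]}\mathcal N$. By Propositions~\ref{step1} and~\ref{besov},
\[
\mathsf B(t)\le CM(t)+C\int_0^\infty r^{1/2}\|\Psi_{z'z'}(\cdot-ir,t)\|_{L^\infty}\frac{dr}r .
\]
For $t\in[T_2,t_1]$ we split the integral into three ranges.
\begin{itemize}
\item For $r\le\lambda^2/N$, Sobolev embedding gives $|\Psi_{z'z'}|\le CN^{1/2}$. This range contributes at most $C\lambda$.
\item For $r\ge\lambda^2$, Cauchy's estimate gives $|\Psi_{z'z'}|\le C/r$. This range contributes at most $C/\lambda$.
\item The remaining range has measure $\log N$ with respect to $dr/r$. There we integrate in time first and use Proposition~\ref{step2}.
\end{itemize}
Since $t_1-T_2\le\lambda\le1$, we get
\[
\int_{T_2}^{t_1}\mathsf B\,dt\le C+C\log N\int_{T^*-2\lambda}^{T^*}(1+M)\,dt .
\]
As $\mathsf A$ is bounded on $[0,T^*)$, \eqref{gronwall} gives
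\[
\log N\le C+\log\mathcal N(T_2)+C\log N\int_{T^*-2\lambda}^{T^*}(1+M)\,dt,
\]
with $C$ independent of $\lambda$ and $t_1$. By \eqref{assume}, we can fix $\lambda$ so small that the last term is at most $\frac12\log N$. Then $N\le C\mathcal N(T_2)^2$ for every $t_1$. So $\mathcal N$ is bounded on $[0,T^*)$.

It follows that $\bar Z_{t,\aa}$ is bounded in $H^{3/2}$. Since $|Z_{,\aa}|\ge c$, it also follows that $1/Z_{,\aa}-1$ is bounded in $H^2$. Multiplication by $1/Z_{,\aa}$ is therefore uniformly bounded on $H^\gamma$ for $0\le\gamma\le2$. Hence every term of $\mathcal E$ is bounded on $[0,T^*)$. This contradicts Theorem~\ref{th:wu}, so \eqref{assume} is impossible.\qed

\section{The proof of Corollary~\ref{cor:main}}\label{proof2}

For $t<T^*$ consider the difference quotient
\[
Q(\aa,\beta',t)=\frac{Z(\aa,t)-Z(\beta',t)}{\aa-\beta'}=\int_0^1Z_{,\aa}\big(\beta'+\theta(\aa-\beta'),t\big)\,d\theta .
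\]
It is continuous on $\R^2$, does not vanish on the diagonal, and tends to $1$ at infinity. So $Z(\cdot,t)$ is one-to-one exactly when $\inf|Q(\cdot,\cdot,t)|>0$. Since $Z_{,\aa}$ is continuous in $t$ with values in $L^\infty$, the set of such times is open in $[0,T^*)$. Hence $T_*>0$.

Suppose that $T_*<\infty$. For $t<T_*$ we have $\|\nabla\mathbf v(t)\|_{L^\infty(\Omega(t))}=M(t)$ by \eqref{M}. If $T_*=T^*$, then (1) holds by Theorem~\ref{th:main}. If $T_*<T^*$, then by openness $Z(\cdot,T_*)$ is not one-to-one, and (2) holds. The two alternatives exclude each other, because $M$ is bounded on $[0,T_*]$ in case (2).\qed

\appendix

\section{Some facts from analysis}\label{ineq}

The weight $(1+|x|)^{-7/4}$ belongs to the Muckenhoupt class $A_{3/2}(\R^2)$. The weighted theory of singular integrals \cite[Chapter V]{st} therefore gives the following.

\begin{proposition}\label{riesz}
There is a universal constant $C_*$ such that every vector field $\mathbf f\in L^2(\R^2)$ satisfies
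\[
\int_{\R^2}\frac{|\nabla\Delta^{-1}\dv\mathbf f|^{3/2}}{(1+|x|)^{7/4}}\,dx\le C_*^{3/2}\int_{\R^2}\frac{|\mathbf f|^{3/2}}{(1+|x|)^{7/4}}\,dx .
\]
\end{proposition}

Let $d_{\rm hyp}$ be the distance on $P_-$ defined by the metric $|dz'|/|y'|$.

\begin{proposition}\label{mori}
If $f$ is a $K$-quasiconformal map of $P_-$ onto itself, then
\[
d_{\rm hyp}(f(z_1),f(z_2))\le Kd_{\rm hyp}(z_1,z_2)+K\log16+\log2 .
\]
\end{proposition}

\begin{proof}
Pass to the unit disc, with $z_1=f(z_1)=0$. There $d_{\rm hyp}(0,z)=\log\frac{1+|z|}{1-|z|}$. Mori's theorem \cite[Chapter III]{ah} states that a $K$-quasiconformal map of the disc onto itself that fixes $0$ is H\"older continuous with exponent $1/K$ and constant $16$. Applied to $f^{-1}$, it gives $1-|z_2|\le16(1-|f(z_2)|)^{1/K}$. Now take logarithms.
\end{proof}

Let $\Pi_k$, $k\in\mathbb Z$, be the homogeneous Littlewood--Paley projections.

\begin{proposition}\label{besov}
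Let $f\in H^1(\R)$ satisfy $f=\HH f$, and let $\tilde f$ be its Poisson extension. Then
\[
\sum_{k\in\mathbb Z}\|\Pi_k|D|^{1/2}f\|_{L^\infty}\le C\int_0^\infty r^{1/2}\|\tilde f_{z'}(\cdot-ir)\|_{L^\infty}\frac{dr}r .
\]
The left side controls the norms of $|D|^{1/2}f$ in $L^\infty$, $BMO$ and $B^{0,\infty}_2$.
\end{proposition}

\begin{proof}
We have $\tilde f_{z'}(\cdot-ir)=-i|D|e^{-r|D|}f$. For $2^{-k}\le r\le2^{1-k}$, the kernel of $\Pi_k|D|^{-1/2}e^{r|D|}$ has $L^1$ norm at most $Cr^{1/2}$, by scaling. So for these $r$,
\[
\|\Pi_k|D|^{1/2}f\|_{L^\infty}\le Cr^{1/2}\|\tilde f_{z'}(\cdot-ir)\|_{L^\infty}.
\]
Integrate against $dr/r$ and sum over $k$. The last assertion holds because $|D|^{1/2}f\in L^2$ is the sum of its Littlewood--Paley pieces.
\end{proof}

\section{Identities}\label{iden}

We use the notation of \S\ref{halfplane}. Nothing in this appendix depends on \eqref{assume}.

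\subsection{The pressure}
For $z'\in P_-$ we have
\begin{gather}
|y'|\le\PP\le|y'|+\tfrac12\|F\|_{L^\infty}^2,\qquad2|\PP_{z'}|\le\frac\PP{|y'|},\label{p1}\\
|\PP_{z'z'}|\le\frac1{2\pi}\int\frac{|F(\beta')-F(z')|^2}{|\beta'-z'|^3}\,d\beta' .\label{p2}
\end{gather}
To see this, let $k$ be a complex constant. Formula \eqref{VP} for $\PP$ does not change when $F$ and its boundary value are replaced by $F-k$ and its boundary value, because $\Re(\bar kF)$ is bounded and harmonic. Also $K_{y'}(x'-\beta')=-\frac1\pi\Im\frac1{\beta'-z'}$. We differentiate with $k$ fixed and then take $k=F(z')$. This gives
\begin{align*}
\frac\PP{|y'|}&=1+\frac1{2\pi}\int\frac{|F(\beta')-F(z')|^2}{|\beta'-z'|^2}\,d\beta',\\
2\PP_{z'}&=i+\frac i{2\pi}\int\frac{|F(\beta')-F(z')|^2}{(\beta'-z')^2}\,d\beta',\\
\PP_{z'z'}&=\frac i{2\pi}\int\frac{|F(\beta')-F(z')|^2}{(\beta'-z')^3}\,d\beta' .
\end{align*}
These formulas and \eqref{VP} imply \eqref{p1} and \eqref{p2}. Letting $y'\to0$ and comparing with \eqref{ba}, we also get
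\begin{equation}\label{id0}
-\partial_{y'}\PP=A_1,\qquad G=-iA_1U\qquad\text{on }\partial P_- .
\end{equation}

\subsection{The material derivatives}
By \eqref{VP},
\[
\Psi_{z'}(\dot F-i-G)=\Psi_{z'}F_t-\Psi_tF_{z'}-i(\Psi_{z'}-1)+\partial_{z'}\big(K_{y'}*|Z_t|^2\big).
\]
The right side is bounded and holomorphic. The left side vanishes on $\partial P_-$, by \eqref{interface} and \eqref{id0}. Hence $\dot F=i+G$ in $P_-$. This is the Euler equation, cf.\ \cite[\S2.3]{wu2}.

Since $D_t\Psi=\bar F$, in the coordinates $(z,t)$ we have $D_t=\partial_t+\bar F\partial_z+F\partial_{\bar z}$. Therefore
\begin{equation}\label{comm}
\partial_zD_t=D_t\partial_z+u\,\partial_{\bar z},\qquad\partial_{\bar z}D_t=D_t\partial_{\bar z}+\bar u\,\partial_z .
\end{equation}
Applying \eqref{comm} to $F$ gives
\begin{equation}\label{id1}
G_z=\dot u,\qquad G_{\bar z}=|u|^2,\qquad\Delta_z\PP=-2|u|^2 .
\end{equation}
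In particular $\ddot u=D_tG_z$ exists and is continuous in the interior. Applying the first identity of \eqref{comm} to $\PP$, and then to $G$, gives
\begin{equation}\label{id2}
\dot G=-2q_z-u\bar G,\qquad\ddot u=-2q_{zz}-u_z\bar G-2u|u|^2 .
\end{equation}
We now compute $\partial_{\bar z}\dot G$ in two ways. By \eqref{comm} it equals $D_t|u|^2+\bar u\dot u$. By \eqref{id2} it equals $-2q_{z\bar z}-u\bar{\dot u}$. Comparing the two, and using $\partial_z\bar u=0$, we obtain
\begin{equation}\label{id3}
\Delta_zq=-8\Re(\bar u\,\dot u)=-8\Re\partial_z(\bar uG).
\end{equation}
Finally, expanding $\dot u=G_z=U\partial_{z'}(-2U\PP_{z'})$ gives
\begin{equation}\label{id4}
G\,U_{z'}=\dot u+2U^2\PP_{z'z'} .
\end{equation}

\begin{thebibliography}{99}

\bibitem{ag} S. Agrawal, \emph{Uniform in gravity estimates for 2D water waves}, arXiv:2301.04599.

\bibitem{ah} L. V. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.

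\bibitem{ait} A. Ai, M. Ifrim and D. Tataru, \emph{Two-dimensional gravity waves at low regularity I: Energy estimates}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 43 (2026), 541--614.

\bibitem{abz} T. Alazard, N. Burq and C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014), 71--163.

\bibitem{bkm} J. T. Beale, T. Kato and A. Majda, \emph{Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984), 61--66.

\bibitem{ccfgg} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. 178 (2013), 1061--1134.

\bibitem{cl} D. Christodoulou and H. Lindblad, \emph{On the motion of the free surface of a liquid}, Comm. Pure Appl. Math. 53 (2000), 1536--1602.

\bibitem{cw} W. Craig and C. E. Wayne, \emph{Mathematical aspects of surface water waves}, Russian Math. Surveys 62 (2007), 453--473.

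\bibitem{gi} D. Ginsberg, \emph{On the breakdown of solutions to the incompressible Euler equations with free surface boundary}, arXiv:1811.06154.

\bibitem{hit} J. K. Hunter, M. Ifrim and D. Tataru, \emph{Two dimensional water waves in holomorphic coordinates}, Comm. Math. Phys. 346 (2016), 483--552; arXiv:1401.1252.

\bibitem{iptt} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{kw} R. H. Kinsey and S. Wu, \emph{A priori estimates for two-dimensional water waves with angled crests}, Camb. J. Math. 6 (2018), 93--181.

\bibitem{ms} V. Maz'ya and T. Shaposhnikova, \emph{On pointwise interpolation inequalities for derivatives}, Math. Bohem. 124 (1999), 131--148.

\bibitem{me} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

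\bibitem{po} T. de Poyferr\'e, \emph{Blow-up conditions for gravity water-waves}, arXiv:1407.6881.

\bibitem{st} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton Univ. Press, 1993.

\bibitem{tao} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001), 299--328.

\bibitem{wz} C. Wang and Z. Zhang, \emph{Break-down criterion for the water-wave equation}, arXiv:1303.6029.

\bibitem{wzzz} C. Wang, Z. Zhang, W. Zhao and Y. Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, arXiv:1507.02478.

\bibitem{wu1} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. 130 (1997), 39--72.

\bibitem{wu2} S. Wu, \emph{A blow-up criteria and the existence of 2d gravity water waves with angled crests}, arXiv:1502.05342.

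\bibitem{wu3} S. Wu, \emph{Wellposedness of the 2D full water wave equation in a regime that allows for non-$C^1$ interfaces}, Invent. Math. 217 (2019), 241--375.

\end{thebibliography}

\end{document}
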